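# Minimax risks under network interference to within a factor π/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the design-based minimax risk of every linear causal estimand, under every correctly specified exposure mapping, to within a factor $\pi/2$. The result covers fixed designs, restricted design classes and all designs, and it holds separately for all estimators and for unbiased estimators. Karwa and Airoldi (2026) bound these risks from below by the probabilities and odds that sets of potential outcomes are missing. We replace the probabilities by a matrix and show that the resulting bounds are matched by linear estimators. The constant $\pi/2$ is optimal, and the earlier bounds can be too small by a power of the population size. This proves a conjecture of Chen, Valiant and Valiant (2020), with the best constant. We also find the largest possible order of the price of unbiasedness for two-arm contrasts, and the exact minimax rates for direct, total and contagion effects on random regular graphs and for bipartite dose contrasts.

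## 1. Introduction

In a randomized experiment with interference, each treatment assignment reveals part of a fixed table of potential outcomes. A design and an estimator are judged together by their mean squared error at the least favorable table. The smallest achievable value is the minimax risk. It has three versions, according to whether the design is given, is chosen from a class, or is chosen freely. Each version can be posed with or without requiring unbiasedness.

Karwa and Airoldi (2026), henceforth KA, develop general lower bounds for these problems. Their main theorem considers disjoint sets $B_1,\dots,B_m$ of potential outcomes. If $B_b$ contributes $c_b$ to the estimand and is entirely missing with probability $\rho_P(B_b)$ under the design $P$, then

$$
R_{\rm all}(P)\ge\sum_b c_b^2\,\rho_P(B_b),\qquad
R_{\rm unb}(P)\ge\sum_b c_b^2\,\frac{\rho_P(B_b)}{1-\rho_P(B_b)}.\tag{1}
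$$

Upper bounds are then constructed for particular experiments, and they match in some cases. In this paper we give bounds that match in every case.

**Overview of the results.** We attach a vector of length at most one to each potential outcome. The estimand becomes a vector $c$, and each assignment reveals a subspace. Let $M_P$ be the expected projection onto the orthogonal complement of that subspace. Theorem 4.1 shows that

$$
R_{\rm all}(P)\asymp\sup\,\langle c,M_Pc\rangle,\qquad
R_{\rm unb}(P)\asymp\sup\,\langle c,M_P(\mathrm{Id}-M_P)^{-1}c\rangle,\tag{2}
$$

where the suprema are over the attached vectors. Each risk lies between $2/\pi$ times its supremum and the supremum itself. The expressions in (1) arise when the vectors are signed coordinate vectors. Analogous formulas hold when the design is optimized.

Theorem 5.1 shows that the constant cannot be improved. It also gives designs for which both risks are of order one, while the best choice of sets in (1) gives only $O(n^{-\epsilon})$ for some $\epsilon>0$.

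We then address several questions left open by KA.

1. *Price of unbiasedness* (Section 4.3). For two-arm contrasts with a free choice of design, unbiasedness multiplies the risk by at most $26\sqrt n$.
2. *Random $d$-regular graphs* (Section 6.1). The direct and contagion effects have rate $d/(n\log d)$, improving the upper bound $d/n$. The total effect has rate $d^2/(n\log d)$; the earlier bounds were $d/n$ and $d^2/n$.
3. *Complex contagion* (Section 6.2). Some $d$-regular graphs have rate $\sqrt d/n$.
4. *Bipartite interference* (Section 7). The factor $\log n$ between the bounds for dose contrasts can be removed.

Section 2 reviews earlier work and Section 3 fixes notation. Sections 4 and 5 contain the general theory, Sections 6 and 7 treat particular interference structures, and Section 8 lists limitations. Proofs are in the appendices.

## 2. Related work

We use the exposure-mapping framework of Aronow and Samii (2017) and KA's representation of it as a sampling problem. Without interference, Hull (2026) and Sudijono, Dobriban and Tchetgen Tchetgen (2026) obtain exact minimax results for the average treatment effect. In survey sampling, Aronow and Lopatto (2026) prove the singleton case of the second bound in (1). They show that it is attained exactly when inclusions are pairwise independent.

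Kandiros, Harshaw and Sävje (2026), henceforth KHS, study the all-design problem for two-arm contrasts under neighborhood interference and moment restrictions. Their upper and lower bounds use different parameters of a conflict graph and do not match in general. Our characterization includes their setting.

**Comparison with Chen, Valiant and Valiant.** Chen, Valiant and Valiant (2020) study mean estimation under a known sampling distribution. Their semidefinite program approximates the risk of the best *linear* estimator, which they call semilinear, within a factor $\pi/2$. For a fixed design and bounded outcomes, the first supremum in (2) is their program, so that upper bound is theirs. They conjecture that nonlinear estimators gain at most a small constant factor, and the largest gain they found was $1.004$. Brown-Cohen (2021) gives faster algorithms and a condition forcing every estimator to have constant error. We prove a matching lower bound for all estimators and show that the supremum of the gain is exactly $\pi/2$.

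**Sources of the methods.** Projecting signs of Gaussian variables onto linear functions is a device of Rietz (1974), used in work on Grothendieck's inequality; see also Nesterov (1998) and Alon and Naor (2006). We apply the projection to the estimator. The proofs of KA and of Aronow and Lopatto use Bessel's inequality similarly, with independent signs. Donoho, Liu and MacGibbon (1990) prove near-optimality of linear estimators in Gaussian sequence models, over the same kind of parameter sets that we use. Our extremal example rests on the "$2/\pi$ theorem" of Khot, Kindler, Mossel and O'Donnell (2007).

## 3. Potential outcomes and the three minimax problems

Let $\mathcal Z_0\subseteq\{0,1\}^n$ be the feasible assignments, and let $K$ be the finite set of unit–exposure pairs. An assignment $z$ reveals the entries of the table $Y\in\mathbb R^K$ in a set $O(z)\subseteq K$. The sets $\mathcal E=\{O(z):z\in\mathcal Z_0\}$ are the hyperedges of KA's sampling hypergraph. The estimand is $\tau(Y)=\sum_ka_kY_k$.

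The table belongs to a class

$$\mathcal Y=\{Y:(Y_k^2)_{k\in K}\in\mathcal V\},$$

where $\mathcal V\subset[0,\infty)^K$ is compact, convex, and contains a vector with positive entries. Taking $\mathcal V=[0,1]^K$ gives the *bounded class* $[-1,1]^K$ of KA. Moment restrictions of any order $q\ge2$ also have this form. Theorem 4.1 and Corollary 4.2 hold for every such class. All other results concern the bounded class.

A design is a law $P$ on $\mathcal Z_0$. An estimator is a function $T(Z,Y_{O(Z)})$, where $Z\sim P$. It is *unbiased* if $\mathbb E_PT=\tau(Y)$ for all $Y\in\mathcal Y$. It is *linear* if $T=\langle w_Z,Y\rangle$, with each $w_z$ supported on $O(z)$. Auxiliary randomization may be used freely: averaging it out given $Z$ preserves linearity and unbiasedness and does not increase the risk.

For a design class $\mathcal C$, put

$$R_{\rm all}(\mathcal C)=\inf_{P\in\mathcal C}\ \inf_T\ \sup_{Y\in\mathcal Y}\mathbb E_P\{T-\tau(Y)\}^2 .$$

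Restricting to unbiased estimators defines $R_{\rm unb}(\mathcal C)$, with $\inf\varnothing=\infty$. For $\eta\in\{{\rm all},{\rm unb}\}$, restricting further to linear estimators defines $R^{\rm lin}_\eta(\mathcal C)$. We write $R_\eta(P)$ when $\mathcal C=\{P\}$, and $R^*_\eta$ when all designs are allowed. The letter $C$ denotes constants that may change between occurrences.

## 4. Minimax risks from missing directions

### 4.1 Matching bounds for a design or a design class

**Definition 4.1 (Configuration and missingness matrix).** A *configuration* is a family $v=(v_k)_{k\in K}$ in a Euclidean space with $(|v_k|^2)_k\in\mathcal V$. Put $c=\sum_ka_kv_k$. For $E\in\mathcal E$, let $\Pi_E$ be the orthogonal projection onto $L_E=\operatorname{span}\{v_k:k\in E\}$. The *missingness matrix* is

$$M_P=\mathrm{Id}-\mathbb E_P\,\Pi_{O(Z)}.$$

Define

$$\Phi_{\rm all}(P,v)=\langle c,M_Pc\rangle,\qquad
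\Phi_{\rm unb}(P,v)=\langle c,M_P(\mathrm{Id}-M_P)^{-1}c\rangle .$$

The inverse is taken on the range of $\mathrm{Id}-M_P$, and $\Phi_{\rm unb}=\infty$ if $c$ is outside that range. Finally, let

$$\Gamma_\eta(\mathcal C)=\sup_v\ \inf_{P\in\mathcal C}\Phi_\eta(P,v).$$

**Theorem 4.1 (Characterization of the minimax risks).** *Let $\mathcal C$ be a nonempty convex class of designs, possibly a single design. For $\eta\in\{{\rm all},{\rm unb}\}$,*

$$\frac2\pi\,\Gamma_\eta(\mathcal C)\le R_\eta(\mathcal C)\le R_\eta^{\rm lin}(\mathcal C)\le\Gamma_\eta(\mathcal C).$$

*For an arbitrary class $\mathcal C$, the same inequalities hold with $\inf_{P\in\mathcal C}\Gamma_\eta(\{P\})$ in place of $\Gamma_\eta(\mathcal C)$.*

The proof is in Appendix A. The lower bound uses the prior $Y_k=|v_k|\operatorname{sign}\langle v_k,g\rangle$, where $g$ is a standard Gaussian vector. We do not compute its posterior. It suffices to note that the covariance of any estimator with $g$ lies in the observed subspace. The upper bound follows by convex duality.

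**Remark 4.1 (Packings as configurations).** Given disjoint sets $B_b$ and signs $s_k$, put $v_k=s_ke_b$ for $k\in B_b$ and $v_k=0$ elsewhere. Then $c_b=\sum_{k\in B_b}a_ks_k$ and $M_P=\operatorname{diag}(\rho_P(B_b))$. Thus $\Phi_{\rm all}$ and $\Phi_{\rm unb}$ are the right sides of (1). For these configurations, our proof also works with a vector of independent signs in place of $g$. The factor $2/\pi$ then becomes one, which recovers (1) exactly.

**Remark 4.2 (Random targets).** Chen, Valiant and Valiant allow the vector $a$ to be drawn together with the sample and shown to the statistician. For $\eta={\rm all}$, our proof applies unchanged with $a$ and $c$ depending on the draw. Hence $R^{\rm lin}_{\rm all}\le(\pi/2)R_{\rm all}$ in their model, which proves their conjecture.

### 4.2 The all-design problem

When every design is allowed, the inner infimum can be evaluated. For a configuration $v$, put

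$$\|c\|_v=\inf\Big\{\sum_{E\in\mathcal E}|x_E|:\ x_E\in L_E,\ \sum_Ex_E=c\Big\}.$$

**Corollary 4.2 (All-design risks).** *We have $(2/\pi)\Gamma^*_\eta\le R^*_\eta\le\Gamma^*_\eta$, where*

$$\Gamma^*_{\rm all}=\sup_v\ \min_{E\in\mathcal E}\operatorname{dist}(c,L_E)^2,\qquad
\Gamma^*_{\rm unb}=\sup_v\big\{\|c\|_v^2-|c|^2\big\}.$$

An estimand is therefore hard to estimate exactly when some configuration keeps $c$ far from every observable subspace. The second formula is an analogue of Elfving's (1952) theorem on optimal regression designs.

### 4.3 The price of unbiasedness

KA call $R_{\rm unb}/R_{\rm all}$ the price of unbiasedness and ask when it stays bounded. By Theorem 4.1, it equals $\Gamma_{\rm unb}/\Gamma_{\rm all}$ within a factor $\pi/2$. For the all-design problem there is also a universal bound.

**Theorem 4.3 (Largest price of unbiasedness).** *If every $k$ with $a_k\ne0$ lies in some hyperedge, then*

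$$R^*_{\rm unb}\le13\,\|a\|_1\sqrt{R^*_{\rm all}}.$$

*In particular, for a contrast of two distinct attainable exposures per unit,*

$$\tau(Y)=\frac1n\sum_{i=1}^n\{Y_i(+)-Y_i(-)\},\tag{3}$$

*we have $R^*_{\rm unb}\le26\sqrt n\,R^*_{\rm all}$.*

The core–periphery graphs of KA (Section 8.1) have price of order $\sqrt n$, so they are extremal. The theorem also shows that if a contrast (3) can be estimated with vanishing risk, then it can be so estimated without bias.

## 5. Sharpness under a fixed design

The following experiment has no interference. Let $D$ be odd and $r$ even, and suppose

$$t=1-2r/D\in[D^{-1/2},1/8].$$

The $n=2^{D-1}$ units are the points of $H=\{x\in\{\pm1\}^D:\prod_jx_j=1\}$. The estimand is the mean outcome under treatment. For $u\in H$, let

$$S_u=\{x\in H:\langle x,u\rangle=tD\},$$

the Hamming sphere of radius $r$ about $u$. With probability $\sqrt t$, the design $P$ treats everyone. Otherwise it treats $S_U$, with $U$ uniform on $H$.

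**Theorem 5.1 (Optimality of the constant, and the gap for packings).** *There are universal constants $C,\epsilon>0$ with the following properties.*

*(i) The design above satisfies*

$$R^{\rm lin}_{\rm all}(P)\ge(1-\sqrt t)(1-2t)\,t^2,\qquad
R_{\rm unb}(P)\le\Big(\frac2\pi+C\sqrt t\Big)t^2 .$$

*Hence, as $t\to0$, we have $R_\eta/\Gamma_\eta\to2/\pi$ and $R_\eta^{\rm lin}/\Gamma_\eta\to1$ for both estimator classes.*

*(ii) If $t\ge1/16$, then $R_{\rm all}(P)\ge\epsilon$, while both right sides of (1) are at most $Cn^{-\epsilon}$ for every packing and every choice of signs.*

To first order in $t$, the error of the sample mean comes from the part of the outcome function that is linear in $x$. A nonlinear estimator can detect the few large coefficients of this part and correct for them. Because the outcomes are bounded, the remaining coefficients have squared sum at most $2/\pi+o(1)$. The proof is in Appendix B.

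## 6. Neighborhood interference

Theorem 4.1 shows that linear estimators suffice for optimal rates. In this section and the next, we construct such estimators explicitly. The corresponding lower bounds are based on results of KA.

Let $G$ be the interference graph, and allow all assignments. We consider three contrasts of the form (3).

- The *direct effect* (DTE) compares treatment and control for a unit whose neighbors are all untreated.
- The *total effect* (TTE) compares a fully treated closed neighborhood with a fully untreated one.
- The *contagion effect* compares a treated unit having at least $\theta$ treated neighbors with the same treated unit having fewer. Here $\theta\ge1$ is fixed, and outcomes depend on the neighbors only through this threshold.

### 6.1 Random regular graphs

Let $B$ be a symmetric zero–one $n\times n$ matrix with unit diagonal. Call a set $I$ *independent* if $B_{ij}=0$ for all distinct $i,j\in I$. We call $B$ a *conflict matrix* for (3) if every choice of one arm per unit of an independent set can be observed under a single assignment. Let $J$ be the all-ones matrix.

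**Proposition 6.1 (A logarithmic gain from expansion).** *Suppose a conflict matrix $B$ has row sums at most $\Delta\le2n/3$ and satisfies $\|B-(\Delta/n)J\|_{\rm op}\le\Lambda<\Delta$. Then, for a universal constant $C$,*

$$R^*_{\rm unb}\le\frac{C\,\Delta}{n\log(\Delta/\Lambda)}.$$

As in the independent-set designs of KA, we select an independent set and choose the arms by fair coins. For sparse conflicts, we draw the set from a hard-core model whose activities are tuned to equalize the inclusion probabilities. Its covariances are controlled by a theorem of Chen, Chen, Chen, Yin and Zhang (2025). For dense conflicts, we select greedily and then remove the bias.

**Theorem 6.2 (Rates on random regular graphs).** *Let $G$ be a uniformly random simple $d$-regular graph, and let $d_0$ be a sufficiently large constant. With probability $1-o(1)$ as $n\to\infty$, both $R^*_{\rm all}$ and $R^*_{\rm unb}$ have order*

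1. *$d/(n\log d)$ for the DTE, if $d_0\le d\le n/2$;*
2. *$d^2/(n\log d)$ for the TTE, if $d\ge d_0$ is fixed;*
3. *$d/(n\log d)$ for the contagion effect, if $d\ge d_0$ is fixed.*

*The implied constants do not depend on $d$ or $n$. In part 3, they and $d_0$ may depend on $\theta$.*

On these graphs, the total effect is thus harder than the direct effect by a factor of order $d$.

### 6.2 The smallest contagion risk on regular graphs

KA (Section 8.3) prove that the contagion effect has $R^*_{\rm all}\gtrsim_\theta\sqrt d/n$ on every $d$-regular graph with $d\ge16\theta$ and $n\ge4\sqrt d$. They ask whether this order is attained. KHS give tightness examples for their own bounds on the DTE.

Let $q$ be an odd prime power. Color half of the $q+1$ directions of the affine plane $\mathbb F_q^2$ red and the rest blue. On $\mathbb F_q^2\times\{0,\dots,\theta\}$, join two distinct vertices $(x,s)$ and $(x',s')$ if either $x=x'$, or $s=s'$ and $x-x'$ has a red direction. Let $G$ be a disjoint union of copies of this graph. It is regular of degree $d=(q^2-1)/2+\theta$.

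**Theorem 6.3 (The order $\sqrt d/n$ is attained).** *For the contagion effect on this graph,*

$$R^*_{\rm unb}\le12(\theta+1)\frac{\sqrt{2d}}{n}.$$

*Hence both minimax risks have order $\sqrt d/n$ when $d\ge16\theta$, with constants depending only on $\theta$.*

The proofs for this section are in Appendix C.

## 7. Bipartite interference

Each of $n$ outcome units independently draws a uniform $d$-subset $A_i$ of a pool of $M$ treatment units. Its exposure is the number of treated units in $A_i$. The estimand is $n^{-1}\sum_i\{Y_i(k)-Y_i(k')\}$, where $0<k'<k<d$. Put $s=\sqrt{\min\{k,d-k\}+1}$.

**Theorem 7.1 (Rate for nearby interior doses).** *Suppose $n\ge3$, $M\ge16$, $3\le d\le\sqrt M$, $k-k'\le c_0s$ and $M\asymp n/s$. With probability at least $1-2/n^2$ over the graph,*

$$R^*_{\rm all}\asymp R^*_{\rm unb}\asymp s/n.$$

*The constants depend only on $c_0$ and on those in $M\asymp n/s$.*

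Under these assumptions, KA (Section 9) obtain the lower bound $s/n$ and the upper bound $s\log n/n$. We keep their design and estimator. Their logarithm comes from matrix concentration for an operator norm. Appendix D instead bounds the supremum over bounded tables directly.

## 8. Discussion

Theorem 4.1 reduces each minimax problem, up to the factor $\pi/2$, to an optimization over Gram matrices. That optimization involves every hyperedge, and there may be exponentially many. We therefore claim no polynomial-time algorithm, and the result does not conflict with the hardness conjectures of KHS.

Parts 2 and 3 of Theorem 6.2 are proved only for fixed degree. We have also not evaluated the rate of the total effect on arbitrary spectral expanders.

## Appendix A. Supporting results for Section 4

### A.1 A least-squares lemma

**Lemma A.1.** *Fix $P$ and $v$. Let $u$ range over finitely valued random vectors, defined jointly with $Z\sim P$, such that $u\in L_{O(Z)}$. The infimum of $\mathbb E|u-c|^2$ is $\Phi_{\rm all}(P,v)$. Under the additional constraint $\mathbb Eu=c$, it is $\Phi_{\rm unb}(P,v)$.*

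*Proof.* Without the constraint, $u=\Pi_{O(Z)}c$ is optimal and gives $\langle c,M_Pc\rangle$.

For the second claim, put $N=\mathbb E\,\Pi_{O(Z)}$. Its range is the sum of the spaces $L_{O(z)}$ with $P(z)>0$. If $c$ is outside this range, no $u$ has mean $c$. Otherwise let $h=N^{-1}c$ and $u^*=\Pi_{O(Z)}h$, so that $\mathbb Eu^*=c$. For every feasible $u$,

$$\mathbb E\langle u-u^*,u^*\rangle=\mathbb E\langle u-u^*,h\rangle=0 .$$

Hence $\mathbb E|u|^2\ge\mathbb E|u^*|^2=\langle c,N^{-1}c\rangle$. Subtracting $|c|^2$ gives $\Phi_{\rm unb}(P,v)$. ∎

### A.2 Proof of Theorem 4.1

*Lower bound.* Fix a design $P\in\mathcal C$, an estimator $T$ and a configuration $v$ in $\mathbb R^m$. Let $g\sim N(0,\mathrm{Id}_m)$ be independent of $Z$, and set

$$Y_k=|v_k|\operatorname{sign}\langle v_k,g\rangle .$$

This prior is supported on finitely many tables in $\mathcal Y$. With $\kappa=\sqrt{2/\pi}$, we have $\mathbb E_g[Y_kg]=\kappa v_k$, and so $\mathbb E_g[\tau(Y)g]=\kappa c$.

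For each assignment $z$, define

$$u_z=\kappa^{-1}\,\mathbb E_g\big[T(z,Y_{O(z)})\,g\big].$$

The observed outcomes $Y_{O(z)}$ are functions of $\Pi_{O(z)}g$. The vector $g-\Pi_{O(z)}g$ is centered and independent of them. Therefore $u_z\in L_{O(z)}$.

The coordinates of $g$ are orthonormal in $L^2$, so Bessel's inequality gives

$$\mathbb E_g\{T(z,Y_{O(z)})-\tau(Y)\}^2\ge\big|\mathbb E_g[\{T(z,Y_{O(z)})-\tau(Y)\}g]\big|^2=\kappa^2|u_z-c|^2 .$$

Averaging over $z$ shows that the worst-case risk is at least $\kappa^2\,\mathbb E|u_Z-c|^2$. If $T$ is unbiased, exchanging the two expectations gives

$$\mathbb E\,u_Z=\kappa^{-1}\mathbb E_g[\tau(Y)g]=c.$$

By Lemma A.1, the worst-case risk is at least $(2/\pi)\Phi_\eta(P,v)$. Take the infimum over $T$ and $P$, and then the supremum over $v$.

*Upper bound.* Consider finitely valued random pairs $(Z,w)$ such that the law of $Z$ is in $\mathcal C$ and $w$ is supported on $O(Z)$. When $\eta={\rm unb}$, require also $\mathbb Ew=a$. Let $\mathcal Q$ be the set of the resulting matrices

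$$Q=\mathbb E\,(w-a)(w-a)^\top .$$

The estimator $\langle w,Y\rangle$ has risk $Y^\top QY$. Mixing two pairs mixes their matrices, so $\mathcal Q$ is convex. Let $\mathcal S=\{\Sigma\succeq0:\operatorname{diag}\Sigma\in\mathcal V\}$, which is compact and convex. Put $\phi(\Sigma)=\inf_{Q\in\mathcal Q}\operatorname{tr}(\Sigma Q)$.

Suppose first that $\Sigma\in\mathcal S$ is positive definite. Write $\Sigma=V^\top V$ with $V$ invertible. The columns of $V$ form a configuration $v$ with $c=Va$. The substitution $u=Vw$ is a bijection from vectors supported on $O(z)$ to $L_{O(z)}$. It turns $\mathbb Ew=a$ into $\mathbb Eu=c$, and $\operatorname{tr}(\Sigma Q)$ into $\mathbb E|u-c|^2$. By Lemma A.1,

$$\phi(\Sigma)=\inf_{P\in\mathcal C}\Phi_\eta(P,v)\le\Gamma_\eta(\mathcal C).$$

By the assumption on $\mathcal V$, the set $\mathcal S$ contains a positive definite diagonal matrix $\Sigma_0$. If $\mathcal Q$ is empty, then $\Gamma_\eta(\mathcal C)\ge\phi(\Sigma_0)=\infty$ and there is nothing to prove. Otherwise, for any $\Sigma\in\mathcal S$ and $0<\epsilon<1$,

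$$(1-\epsilon)\phi(\Sigma)\le\phi\big((1-\epsilon)\Sigma+\epsilon\Sigma_0\big)\le\Gamma_\eta(\mathcal C).$$

Thus $\phi\le\Gamma_\eta(\mathcal C)$ on all of $\mathcal S$.

Every $Y\in\mathcal Y$ has $YY^\top\in\mathcal S$. The minimax theorem for a bilinear function on two convex sets, one of them compact (Sion, 1958), now gives

$$R_\eta^{\rm lin}(\mathcal C)\le\inf_{Q\in\mathcal Q}\max_{\Sigma\in\mathcal S}\operatorname{tr}(\Sigma Q)=\sup_{\Sigma\in\mathcal S}\phi(\Sigma)\le\Gamma_\eta(\mathcal C).$$

For an arbitrary class, apply the result to each design and take the infimum. ∎

### A.3 Proof of Corollary 4.2

Since $\Phi_{\rm all}(P,v)=\mathbb E_P\operatorname{dist}(c,L_{O(Z)})^2$, its infimum over designs is the minimum over hyperedges.

For the unbiased formula, let $u$ be as in Lemma A.1, with mean $c$. The vectors $x_E=\mathbb E[u\,\mathbf 1\{O(Z)=E\}]$ lie in $L_E$ and sum to $c$. Hence $\mathbb E|u|^2\ge(\mathbb E|u|)^2\ge\|c\|_v^2$.

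Conversely, suppose $c=\sum_Ex_E\ne0$ with $x_E\in L_E$. Select the hyperedge $E$ with probability $p_E$ proportional to $|x_E|$, and put $u=x_E/p_E$. Then $\mathbb Eu=c$ and $\mathbb E|u|^2=(\sum_E|x_E|)^2$. Thus $\inf_P\Phi_{\rm unb}(P,v)=\|c\|_v^2-|c|^2$, which also holds when $c=0$. Apply Theorem 4.1. ∎

### A.4 Proof of Theorem 4.3

We remove the bias by occasionally observing a single outcome. Wan, Liu and Hu (2026) use a related correction in query complexity.

**Lemma A.2.** *Under the assumption of Theorem 4.3, suppose some design and linear estimator have worst-case risk at most $r$ and worst-case absolute bias $\beta$. Then $R^*_{\rm unb}\le6r+4\|a\|_1\beta$.*

*Proof.* Put $A=\|a\|_1$ and $b=a-\mathbb Ew$, so that $\beta=\|b\|_1\le\sqrt r$. We may assume $\beta>0$. Let $p=\beta/(A+2\beta)\le1/2$.

With probability $1-p$, run the given design and report $\langle w,Y\rangle/(1-p)$. Otherwise draw $k$ with probability $|b_k|/\beta$, use an assignment that reveals $Y_k$, and report $\beta\operatorname{sign}(b_k)Y_k/p$. This estimator is unbiased. Its variance is at most

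$$\frac{r+(|\tau|+\beta)^2}{1-p}+\frac{\beta^2}{p}-\tau^2 .$$

This expression increases with $|\tau|$, and $|\tau|\le A$. It is therefore at most $2r+(A+2\beta)^2-A^2\le6r+4A\beta$. ∎

The zero estimator shows that $R^{*,\rm lin}_{\rm all}\le\|a\|_1^2$. Apply Lemma A.2 with $r$ decreasing to $R^{*,\rm lin}_{\rm all}$, and then Theorem 4.1:

$$R^*_{\rm unb}\le10\|a\|_1\sqrt{R^{*,\rm lin}_{\rm all}}\le10\sqrt{\pi/2}\,\|a\|_1\sqrt{R^*_{\rm all}}\le13\|a\|_1\sqrt{R^*_{\rm all}} .$$

For the contrast (3), $\|a\|_1=2$. Every assignment misses at least $n$ of the $2n$ relevant outcomes, so (1) with singleton sets gives $R^*_{\rm all}\ge1/n$. The second claim follows. ∎

## Appendix B. Supporting results for Section 5

Write $y(x)$ for the treated outcome of unit $x\in H$. Control outcomes are set to zero in the lower bound and ignored by the estimator in the upper bound.

### B.1 Linear estimators

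Use the prior that takes $y\equiv1$ with probability $t$, and $y(x)=x_j$ with probability $(1-t)/D$ for each $j$. The estimand is one in the first case and zero in the others.

Fix weights $w$ supported on $S_u$. Put $\alpha=\sum_xw_x$ and $b=\sum_xw_xx\in\mathbb R^D$. Then $\langle b,u\rangle=\alpha tD$, so $|b|^2\ge\alpha^2t^2D$. The squared error averaged over the prior is

$$t(\alpha-1)^2+\frac{1-t}{D}|b|^2\ge t(\alpha-1)^2+(1-t)t^2\alpha^2\ge\frac{(1-t)t^2}{1+t(1-t)}\ge(1-2t)t^2 .$$

The design selects a sphere with probability $1-\sqrt t$. This proves the first inequality of Theorem 5.1(i).

### B.2 A nonlinear estimator

The characters $\chi_A(x)=\prod_{j\in A}x_j$ with $|A|<D/2$ form an orthonormal basis for functions on $H$ under the uniform measure. Write $y=\sum_A\hat y_A\chi_A$ and $\hat y_j=\hat y_{\{j\}}$. Then $\tau=\hat y_\varnothing$ and $\sum_A\hat y_A^2\le1$.

Let $\xi$ be a uniform sign vector with exactly $r$ minus signs. The coordinatewise product $u\xi$ is uniform on $S_u$. Put $\lambda_k=\mathbb E\chi_A(\xi)$ for $|A|=k$, so that $\lambda_0=1$ and $\lambda_1=t$.

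**Lemma B.1.** *For $2\le k<D/2$, we have $k|\lambda_k|\le Ct^2$.*

*Proof.* Squaring $\sum_j\xi_j=tD$ gives $\lambda_2=(t^2D-1)/(D-1)\in[0,t^2]$.

For $k\ge3$, generate $\xi$ by choosing $r$ disjoint pairs of indices uniformly and placing a minus sign on a random member of each pair. This leaves $tD$ indices unpaired. Given the pairs, $\chi_A(\xi)$ has mean zero if some pair has exactly one member in $A$. So $|\lambda_k|$ is at most the probability that no pair is split by $A$.

Reveal the partners of the elements of $A$ one at a time. Until a split occurs, all $D-k>D/2$ indices outside $A$ remain unrevealed. The next element is therefore unpaired with probability at most $2t$, and paired inside $A$ with probability at most $k/D$. At least $\lceil k/2\rceil$ steps are needed to exhaust $A$. Hence

$$|\lambda_k|\le(2t+k/D)^{\lceil k/2\rceil}\le(k+2)^2t^2\,(3/4)^{\lceil k/2\rceil-2},$$

where we used $1/D\le t$ and $2t+k/D\le3/4$. The claim follows. ∎

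*Step 1: the sample mean.* By Lemma B.1,

$$m(u):=\mathbb E_\xi\,y(u\xi)=\tau+t\sum_j\hat y_ju_j+e_0(u),\qquad\mathbb E\,e_0(U)^2\le Ct^4 .\tag{4}$$

*Step 2: estimating the linear coefficients.* The mean of the points of $S_u$ is $tu$, so $u$ is known from the assignment. The quantities

$$h_j(u)=u_j\,\mathbb E_\xi[(\xi_j-t)\,y(u\xi)]$$

are therefore observed. The covariance matrix of $\xi$ is $(1-t^2)\frac{D}{D-1}(\mathrm{Id}-J/D)$, which has norm at most $2$. Since $|y|\le1$, Cauchy–Schwarz gives $\sum_jh_j(u)^2\le2$ for every $u$.

Put $\gamma_{j,A}=\mathbb E[(\xi_j-t)\chi_A(\xi)]$, so that $u_jh_j(u)=\sum_A\gamma_{j,A}\hat y_A\chi_A(u)$. Note that $\gamma_{j,\varnothing}=0$. For $|A|=k\ge1$ and $j\in A$, this coefficient equals $\gamma_k=\lambda_{k-1}-t\lambda_k$. For $j\notin A$ it equals $-k\gamma_k/(D-k)$, by symmetry and because $\sum_j(\xi_j-t)=0$. Parseval's identity gives

$$\mathbb E\sum_j\{h_j(U)-\hat y_j\}^2=\sum_A\hat y_A^2\sum_j\big(\gamma_{j,A}-\mathbf 1\{A=\{j\}\}\big)^2 .$$

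For $k=1$, the inner sum is at most $t^4+1/(D-1)\le Ct^2$. For $k\ge2$, it is at most $2k\gamma_k^2\le Ct^2$, by Lemma B.1 and $\lambda_1=t$. Thus

$$\mathbb E\sum_j\{h_j(U)-\hat y_j\}^2\le Ct^2.\tag{5}$$

*Step 3: correcting the large coefficients.* Let $\psi(x)=\operatorname{sign}(x)(|x|-\sqrt t)_+$, and define

$$T_0=m(U)-t\sum_jU_j\,\psi(h_j(U)).$$

Put $b_j=\hat y_j-\psi(\hat y_j)$. By (4),

$$T_0-\tau=t\sum_jb_jU_j+e(U),\qquad e(u)=e_0(u)+t\sum_ju_j\{\psi(\hat y_j)-\psi(h_j(u))\}.$$

The last sum has at most $3/t$ nonzero terms, since $\sum_j\hat y_j^2\le1$ and $\sum_jh_j^2\le2$. The function $\psi$ is 1-Lipschitz. Cauchy–Schwarz and (5) therefore give $\mathbb E\,e(U)^2\le Ct^3$.

*Step 4: the small coefficients.* This step follows the proof of the $2/\pi$ theorem. Let $\sigma^2=\sum_jb_j^2$. We have $|b_j|\le\sqrt t$ and

$$\sigma^2\le\sum_jb_j\hat y_j=\mathbb E\Big[y(U)\sum_jb_jU_j\Big]\le\mathbb E\Big|\sum_jb_jU_j\Big|.$$

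The first $D-1$ coordinates of $U$ are independent signs. Replacing the last by an independent sign changes the right side by at most $2\sqrt t$. For independent signs $\varepsilon_j$, the Berry–Esseen estimate in O'Donnell (2014, Theorem 5.16) gives

$$\mathbb E\Big|\sum_jb_j\varepsilon_j\Big|\le\sqrt{2/\pi}\,\sigma+C\max_j|b_j| .$$

Thus $\sigma^2\le\sqrt{2/\pi}\,\sigma+C\sqrt t$, and so $\sigma\le\sqrt{2/\pi}+C\sqrt t$. Together with Step 3, this yields

$$\mathbb E(T_0-\tau)^2\le(t\sigma+Ct^{3/2})^2\le(2/\pi+C\sqrt t)\,t^2 .$$

The bias $\beta(y)=\mathbb ET_0-\tau=\mathbb E\,e(U)$ satisfies $\beta(y)^2\le Ct^3$.

*Step 5: removing the bias.* When a sphere is treated, report $T_0$. When everyone is treated, $y$ is known, and we report $\tau-(1-\sqrt t)\beta(y)/\sqrt t$. This estimator is unbiased. Its variance is at most $\mathbb E(T_0-\tau)^2+Ct^{5/2}$, which proves the second inequality of Theorem 5.1(i).

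Since $R_{\rm all}\le R_{\rm unb}$ and $R^{\rm lin}_{\rm all}\le R^{\rm lin}_{\rm unb}$, we obtain $R^{\rm lin}_\eta/R_\eta\ge\pi/2-o(1)$ for both classes. Theorem 4.1 then forces the two stated limits. ∎

### B.3 Proof of Theorem 5.1(ii)

The lower bound on $R_{\rm all}(P)$ follows from part (i) and Theorem 4.1.

For the packings, we use the two-family theorem of Frankl and Rödl (1987), in the following case. There is $\epsilon_0>0$ such that, if $l\in[D/5,3D/10]$ is an integer and families $\mathcal F,\mathcal F'$ of subsets of $[D]$ satisfy $|F\cap F'|\ne l$ for all $F\in\mathcal F$ and $F'\in\mathcal F'$, then $|\mathcal F||\mathcal F'|\le(4-\epsilon_0)^D$.

Let $B\subseteq H$ be nonempty, and let $B'=\{u\in H:S_u\cap B=\varnothing\}$. Identify sign vectors with their sets of minus signs. No member of $B$ is at Hamming distance $r$ from a member of $B'$. Keep only the sets of the most frequent size in each family, say $f$ and $f'$. This reduces $|B||B'|$ by a factor of at most $(D+1)^2$.

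If $f$ or $f'$ differs from $D/2$ by more than $D/100$, Hoeffding's inequality shows that the corresponding family has exponentially small density. Otherwise $l=(f+f'-r)/2$ is an integer in $[D/5,3D/10]$, because $f,f',r$ are even and $7D/16\le r\le15D/32$. Intersections of size $l$ do not occur, so the Frankl–Rödl theorem applies. In both cases,

$$\frac{|B|}{n}\,\rho_P(B)\le\frac{|B||B'|}{n^2}\le Cn^{-\epsilon}.$$

Any packing has $|c_b|\le|B_b|/n$ and $\sum_b|B_b|\le n$. Hence $\sum_bc_b^2\rho_P(B_b)\le Cn^{-\epsilon}$. Finally, $1-\rho_P(B_b)\ge\sqrt t\ge1/4$, so the odds are at most four times the probabilities. ∎

## Appendix C. Supporting results for Section 6

### C.1 Proof of Proposition 6.1

Put $\rho=\Delta/n$ and $\ell=\log(\Delta/\Lambda)$. We must attain variance $O(\rho/\ell)$.

Both designs below select an independent set and give each selected unit an arm by an independent fair coin. Let $W_i$ be $2Y_i(+)$ or $-2Y_i(-)$ according to the coin. Then $|W_i|\le2$, and $W_i$ has mean $\delta_i=Y_i(+)-Y_i(-)$.

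**Case 1: $\rho\ell\le1$.** The hard-core model with activities $\lambda_i>0$ gives an independent set $I$ probability $\prod_{i\in I}\lambda_i/\Xi$, where $\Xi$ is the normalizing constant. Write $\pi_i=\Pr(i\in I)$.

We use the trickle-down theorem for field dynamics of Chen, Chen, Chen, Yin and Zhang (2025), in the following case. It also follows from the Poincaré inequality of Göbel et al. (2026, Theorem 1.2). If $B\succeq-\Lambda\,\mathrm{Id}$ and all $\lambda_i\le\lambda_0:=1/(2\Lambda)$, then for every vector $f$,

$$\operatorname{Var}\Big(\sum_{i\in I}f_i\Big)\le2\sum_i\pi_if_i^2 .\tag{6}$$

Our hypothesis gives $B\succeq\rho J-\Lambda\,\mathrm{Id}\succeq-\Lambda\,\mathrm{Id}$.

We claim that some activities $\lambda_i\le\lambda_0$ give $\pi_i=p:=\ell/(8\Delta)$ for every $i$. Maximize $p\sum_i\log\lambda_i-\log\Xi$ over $(0,\lambda_0]^n$. A maximizer exists because $\Xi\ge1$. The first-order conditions give $\pi_i\le p$ for all $i$, with equality whenever $\lambda_i<\lambda_0$. It remains to exclude $\lambda_i=\lambda_0$.

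Fix $i$, and let $N=\{j:B_{ij}=1\}$ and $X=|I\cap N|$. Multiply the activities in $N$ by $s\in(0,1]$, and let $m(s)$ be the resulting mean of $X$. Then $sm'(s)=\operatorname{Var}_sX\ge0$, so

$$m(s)\le m(1)\le\Delta p=\ell/8\le1/(8\rho).$$

Set $x_j=s\lambda_j$ if $j\in N$ and $B_{jk}=0$ for all $k\in I$. Set $x_j=0$ otherwise, and let $S=\sum_jx_j$. Removing one element or two elements from $I$ gives the identities

$$\mathbb E_sX=\mathbb E_sS,\qquad\mathbb E_sX(X-1)=\mathbb E_s[S^2-x^\top Bx].$$

Moreover, $x^\top Bx\le\rho S^2+\Lambda|x|^2\le\rho S^2+S/2$. Since $\mathbb E_sS^2\ge m^2$,

$$sm'(s)=\operatorname{Var}_sX\ge(1-\rho)m^2-\tfrac12m+m-m^2=m(\tfrac12-\rho m)\ge\tfrac38m .$$

Integrating gives $m(s)\le m(1)s^{3/8}$. Hence, in the original model,

$$-\log\Pr(X=0)=\int_0^1\frac{m(s)}s\,ds\le\tfrac83m(1)\le\ell/3 .$$

If $\lambda_i=\lambda_0=e^\ell/(2\Delta)$, then

$$\pi_i=\lambda_0\Pr(X=0)\ge e^{2\ell/3}/(2\Delta)>p.$$

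This contradiction proves the claim.

With these activities, $\hat\tau=(np)^{-1}\sum_{i\in I}W_i$ is unbiased. Conditioning on $I$ and applying (6) to $f=\delta$ gives

$$\operatorname{Var}\hat\tau\le\frac{4np+8np}{(np)^2}=\frac{96\rho}{\ell}.$$

**Case 2: $\rho\ell>1$.** Let $L=\lceil\ell/(4\rho)\rceil$ and $U_0=[n]$. For $t=1,\dots,L$, draw $j_t$ uniformly from $U_{t-1}$ and put $U_t=\{i\in U_{t-1}:B_{ij_t}=0\}$. If $U_{t-1}$ is empty, nothing is drawn and the corresponding terms below are zero. The selected units form an independent set.

For $f\in\mathbb R^n$, define

$$X_t(f)=\frac{1}{n(1-\rho)^t}\sum_{i\in U_t}f_i .$$

Then

$$X_t(f)-X_{t-1}(f)=-\frac{\big[(B-\rho J)(f\mathbf 1_{U_{t-1}})\big]_{j_t}}{n(1-\rho)^t}.$$

Suppose $|f_i|\le1$. Given the past, the numerator has second moment at most $\Lambda^2|U_{t-1}|/|U_{t-1}|=\Lambda^2$. For $t<L$ we have $(1-\rho)^{-t}\le e^{2\rho t}\le e^{\ell/2}$, because $\rho\le2/3$. The triangle inequality in $L^2$ gives

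$$\|X_t(f)-X_0(f)\|_2\le\frac{\Lambda}{n\rho}(1-\rho)^{-t}\le e^{-\ell/2},\qquad t<L.\tag{7}$$

Use the linear estimator $\hat\tau=L^{-1}\sum_{t=1}^LX_{t-1}(\mathbf 1)W_{j_t}$. Given the past, its $t$th summand has mean $X_{t-1}(\delta)$. By (7), the summand has second moment at most $16$.

Since $X_0(\delta)=\tau$, the error $\hat\tau-\tau$ is the sum of two terms. The first is an average of martingale differences, with second moment at most $16/L$. The second is the average of $X_{t-1}(\delta)-X_0(\delta)$, with $L^2$ norm at most $2e^{-\ell/2}$. So the risk is at most $32/L+8e^{-\ell}$ and the bias is at most $2e^{-\ell/2}$. Lemma A.2 gives

$$R^*_{\rm unb}\le C(1/L+e^{-\ell/2})\le C\rho/\ell,$$

where the last step uses $e^{-\ell/2}\le C/\ell^2\le C\rho/\ell$. ∎

### C.2 Proof of Theorem 6.2

Let $A$ be the adjacency matrix of $G$. Each of the following facts holds with probability $1-o(1)$.

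- For $3\le d\le n/2$, $\|A-(d/n)J\|_{\rm op}\le C\sqrt d$ (Cook, Goldstein and Johnson, 2018; Tikhomirov and Youssef, 2019).
- For fixed $d$, every ball of radius four contains at most one cycle (Lubetzky and Sly, 2010).

*Upper bounds.* In each case we give a symmetric nonnegative integer matrix $F$ with constant row sums $\Delta$, whose support $B=\mathbf 1\{F>0\}$ is a conflict matrix. The norm of $F-B$ is at most its largest row sum. It suffices to show $\Delta/\Lambda\gtrsim\sqrt d$ and apply Proposition 6.1.

For the DTE, take $F=B=A+\mathrm{Id}$. Treating any subset of an independent set, and no one else, reveals the required arms. Here $\Delta=d+1$ and $\Lambda=O(\sqrt d)$.

For the TTE, take $F=(A+\mathrm{Id})^2$ and $\Delta=(d+1)^2$. Units in an independent set have disjoint closed neighborhoods, which can be assigned separately. By the second fact, each ball of radius two has at least $d^2-1$ vertices. The row sums of $F-B$ are therefore at most $2d+2$. By the first fact, $\|F-(\Delta/n)J\|_{\rm op}=O(d)$. So $\Lambda=O(d)$.

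For the contagion effect, write $A$ as a sum of $d$ permutation matrices, using König's theorem. Let $X$ be the identity plus $\theta$ of these matrices. Column $i$ of $X$ indicates a star $S_i$ consisting of $i$ and $\theta$ of its neighbors. Each vertex lies in $\theta+1$ stars. Take

$$F=X^\top(A+\mathrm{Id})X,\qquad\Delta=(\theta+1)^2(d+1).$$

Then $\|F-(\Delta/n)J\|_{\rm op}=O_\theta(\sqrt d)$. Stars indexed by an independent set are disjoint and mutually nonadjacent. Treating $S_i$ reveals the high arm of $i$, and treating only $i$ reveals the low arm.

Entries of $F$ are at most $(\theta+1)^2$. If $F_{ij}\ge2$, then $S_j$ meets either $S_i$ or a cycle of length at most six within distance four of $i$. There is at most one such cycle, so only $O_\theta(1)$ indices $j$ qualify. The row sums of $F-B$ are thus $O_\theta(1)$, and $\Lambda=O_\theta(\sqrt d)$.

*Lower bounds.* The lower bounds in parts 1 and 3 are proved by KA (Sections 8.1 and 8.3). For the TTE, KA (Section 8.2) show that $R^*_{\rm all}\ge1/(16m)$ whenever $G$ has no two $m$-sets at distance at least three. We verify this condition for

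$$m=\lceil48\,n\log d/d^2\rceil .$$

For fixed $d$, a uniform pairing of the $dn$ half-edges gives a simple graph with probability bounded away from zero (Bollobás, 1980). It therefore suffices to work in the pairing model. Fix disjoint $m$-sets $S$ and $S'$.

Pair the half-edges of $S$ one at a time. Call a step a collision if the partner belongs to $S$ or to a vertex already reached. Each step is a collision with conditional probability at most $(d+1)m/(n-2m)\le2dm/n$. For large $d$, the probability of at least $dm/4$ collisions is at most

$$2^{dm}(2dm/n)^{dm/4}\le e^{-dm}.$$

A collision uses at most two half-edges of $S$. With fewer than $dm/4$ collisions, $S$ therefore has at least $dm/2$ outside neighbors. These carry at least $d^2m/2-dm\ge d^2m/4$ unpaired half-edges.

If $S'$ is at distance at least three from $S$, none of its half-edges has been paired so far. Pairing them takes at least $dm/2$ steps, and each step must avoid the half-edges just counted. This has probability at most

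$$\Big(1-\frac{dm}{4n}\Big)^{dm/2}\le e^{-d^2m^2/(8n)}\le d^{-6m}.$$

There are at most $(en/m)^{2m}\le d^{4m}$ pairs $(S,S')$. The union bound $d^{4m}(e^{-dm}+d^{-6m})$ tends to zero. ∎

### C.3 Proof of Theorem 6.3

Independently in each component, choose a uniform blue line $L$. For each $x\in L$, toss a fair coin.

- On heads, treat all $\theta+1$ vertices $(x,s)$. Let $W_x$ be twice their mean outcome.
- On tails, treat one uniformly chosen vertex $(x,s)$. Let $W_x$ be minus twice its outcome.

Treat no one else. Vertices over distinct points of $L$ are nonadjacent. A treated vertex therefore has exactly $\theta$ treated neighbors after heads and none after tails. Thus $|W_x|\le2$, and its mean $f(x)$ is the average contagion effect of the vertices over $x$.

Estimate the effect in the component by $q^{-1}\sum_{x\in L}W_x$. This is unbiased, because the lines in each direction partition the plane. Its variance given $L$ is at most $4/q$.

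Let $f_0$ be $f$ minus its mean over the plane. Each point lies on $q+1$ lines, and each pair of points lies on one. Hence

$$\sum_{\text{all lines }L}\Big(\sum_{x\in L}f_0(x)\Big)^2=q\sum_xf_0(x)^2\le4q^3 .$$

There are $q(q+1)/2$ blue lines, so the conditional mean $q^{-1}\sum_{x\in L}f(x)$ has variance at most $8/(q+1)$. The total variance in one component is at most $12/q$.

Averaging over the $n/\{(\theta+1)q^2\}$ independent components gives variance at most $12(\theta+1)q/n$. Finally, $q\le\sqrt{2d}$. ∎

## Appendix D. Supporting results for Section 7

We prove Theorem 7.1. KA (Appendix G) show that $R^*_{\rm all}\gtrsim s/n$ with probability at least $1-n^{-2}$.

Their design treats a uniform subset $T$ of the pool, of size nearest to $M(k+k')/(2d)$. Fix $j\in\{k,k'\}$. For a $d$-set $A$, put $\pi_j=\Pr(|A\cap T|=j)$ and

$$g_A(T)=\mathbf 1\{|A\cap T|=j\}/\pi_j-1,$$

viewed as an element of $L^2$ of the design. The lemma on the population covariance operator in the same appendix gives numbers $L=Cs$ and $\gamma=C/M$ such that

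$$\|g_A\|^2\le L,\qquad\mathbb E_A\langle g_A,h\rangle^2\le\gamma\quad\text{whenever }\|h\|\le1,$$

where $\mathbb E_A$ averages over a uniform $d$-set.

The Horvitz–Thompson estimator of the dose-$j$ mean is unbiased, with error $n^{-1}\sum_iY_i(j)g_{A_i}$. Its largest standard deviation over bounded tables is therefore $\sqrt L\,\Psi/n$, where

$$\Psi=\sup_{\|h\|\le1}\ \sum_{i=1}^n\frac{|\langle g_{A_i},h\rangle|}{\sqrt L}.$$

Let $\varepsilon_i$ be independent signs. Symmetrization and the contraction inequality give

$$\mathbb E\Psi\le n\sqrt{\gamma/L}+\frac2{\sqrt L}\,\mathbb E\Big\|\sum_i\varepsilon_ig_{A_i}\Big\|\le n\sqrt{\gamma/L}+2\sqrt n=:\mu .$$

The variable $\Psi$ is a supremum of sums of independent terms in $[0,1]$, and so is self-bounding. By Boucheron, Lugosi and Massart (2013, Theorem 6.12),

$$\Pr(\Psi\ge\mathbb E\Psi+x)\le\exp\{-x^2/(2\mathbb E\Psi+2x/3)\}.$$

Taking $x=3\mu$ gives $\Pr(\Psi\ge4\mu)\le e^{-9\sqrt n/2}\le1/(2n^2)$.

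Hence, with probability at least $1-n^{-2}$, the estimators of both dose means have worst-case variance at most

$$16\big(\sqrt\gamma+2\sqrt{L/n}\big)^2\le C(1/M+s/n)\le Cs/n .$$

Their difference has variance at most four times this bound. Intersecting with the event on which the lower bound holds completes the proof. ∎
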